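# Helping Effects in Hidden Markov Models: Learning Every Stationary Reversible Model in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Learning the law of a hidden Markov model from sample paths is in general as hard as learning parity with noise. For a growing number of states, known polynomial-time methods need either well-conditioned moment matrices or queries to conditional distributions. We show that neither is needed when the hidden chain is stationary and reversible. With $k$ states and $\ell$ symbols, the law of $T$ consecutive observations can be learned to total variation error $\epsilon$ in time polynomial in $k,\ell,T$ and $1/\epsilon$. No condition is placed on ranks, separation, stationary masses or mixing. The method uses lagged cross-covariances of weighted data, and lets the part of the model already learned supply the weights that expose the rest. It also learns observable models in polynomial time with no condition on the transition matrix. Both results extend to prediction from a single stationary path.

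## 1 Introduction

Hidden Markov models (HMMs) are the basic description of a time series that switches between unobserved regimes. A Markov chain $S_t$ on $[k]$ has initial law $\pi$ and transition matrix $Q$, and state $i$ emits the symbol $x\in[\ell]$ with probability $O(x\mid i)$:
$$P(x_1,\dots,x_T)=\sum_{i_1,\dots,i_T}\pi_{i_1}O(x_1\mid i_1)\prod_{t=2}^TQ(i_{t-1},i_t)\,O(x_t\mid i_t).\tag{1}$$
Polynomially many paths determine this law accurately. The difficulty is computational, because model (1) can encode parity with noise (Kearns et al., 1994; Mossel and Roch, 2006).

Earlier work avoids the obstruction in three ways.

- Spectral methods are polynomial in the inverse singular values of certain moment matrices (Mossel and Roch, 2006; Hsu et al., 2012). Sharan et al. (2017) extend them to some sparse, well-conditioned chains with more states than symbols.
- Counting short windows predicts any HMM to Kullback–Leibler error $\epsilon$ at cost $\ell^{O(\log k/\epsilon)}$ (Sharan et al., 2018). For observable models the cost is quasi-polynomial, by the filter stability theorem of Golowich et al. (2023).
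- Polynomial-time learning is possible if the learner may prescribe a history and query its future (Mahajan et al., 2023; Liu and Moitra, 2025).

Han et al. (2024) attain the optimal prediction risk without assumptions, in time that is polynomial only for bounded $k$ and $\ell$. Recent work on recovering the latent structure studies the role of separation and mixing (Kaddouri and Ndaoud, 2026; Pham et al., 2026).

These results leave open whether a natural qualitative restriction on the hidden chain makes learning from ordinary samples tractable. Reversibility is the first candidate. It holds for random walks on weighted graphs, for birth-and-death chains, and for HMMs of physical systems in equilibrium (Noé et al., 2013). To our knowledge, no subexponential algorithm was known for this class.

An example shows why reversibility matters. Fix a secret $a\in\{0,1\}^L$ and take states $(j,b)$ with $0\le j\le L$ and $b\in\{0,1\}$. For $z\in\{0,1\}$, join $(j-1,b)$ to $(j,b\oplus a_jz)$ through an intermediate state that emits $(j,z)$. State $(j,b)$ emits $j$, together with a noisy copy of $b$ if $j\in\{0,L\}$. A chain that only moves to the right produces noisy parity examples. The simple random walk also makes excursions from level $0$ to level $j$ and back, and these reveal $a_j$ once $a_1,\dots,a_{j-1}$ are known.

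In this paper we show that every stationary reversible HMM can be learned by such bootstrapping, in polynomial time. Our starting point is the work of Liu and Chen (2019) on threshold factor models, which builds on Lam and Yao (2012). They multiply the data by regime indicators at both ends of a lag. The noise drops out of the resulting cross-covariance, and a strong regime helps to estimate a weak one. Our regimes are hidden, so the indicators must be constructed. We obtain them from the Lagrange multipliers of a least squares problem. This step keeps errors from growing exponentially with $T$, and it is the main new ingredient.

Several other ideas are borrowed. The operator representation is that of Jaeger (2000) and Hsu et al. (2012). Identity (3) is reflection positivity (Fröhlich et al., 1978). Fitting bounded coefficients along a history, and enlarging a basis until the fit succeeds, is close to the query algorithms of Liu and Moitra (2025) and especially Golowich et al. (2025). Lemma 2 is the usual determinant argument (Abbasi-Yadkori et al., 2011). Section 3.3 uses the short-memory reduction of Sharan et al. (2018) and Han et al. (2024), and the transcript counting of Dwork et al. (2015).

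Section 2 describes the model. Section 3 gives the procedure and its guarantees, and Section 4 concludes. Regularity conditions and proofs are in the Appendix.

## 2 Model

We study model (1), with $\ell\ge2$, under either of the following conditions.

**Condition R (reversibility).** $\pi_iQ(i,i')=\pi_{i'}Q(i',i)$ for all states $i,i'$. In particular, the chain is stationary.

**Condition O (observability).** For known $r\ge1$ and $\gamma\in(0,1]$, we have $\|\mathcal Oz\|_1\ge\gamma\|z\|_1$ for all $z\in\mathbb R^k$. Here the $i$-th column of $\mathcal O$ is the law of $(X_1,\dots,X_r)$ given $S_1=i$.

**Remark 1.** Only an upper bound $k$ on the number of states is needed. The parameters need not be identifiable, so our target is the law of the observations.

**Remark 2.** Stationarity is an essential part of Condition R. Any layered chain, including the parity chain, becomes reversible after backward transitions of negligible probability are added. It then starts far from equilibrium.

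**Remark 3.** Condition R does not imply Condition O with small $r$. In the example, the two middle states cannot be distinguished from fewer than about $L$ symbols.

We write $x_1^t=(x_1,\dots,x_t)$, $|\cdot|$ for the Euclidean norm and $D_x=\operatorname{diag}(O(x\mid i))_i$. Running time counts arithmetic operations on real numbers, square roots and random draws.

Each condition gives an inner product space $\mathcal H$ of dimension at most $k$, with norm $\|\cdot\|$. It also gives vectors $f_h\in\mathcal H$ indexed by words $h\in[\ell]^t$, operators $A_x$ and linear functionals $\lambda_x$ such that
$$f_{hx}=A_xf_h,\qquad P(hx)=\lambda_x(f_h).\tag{2}$$

Under Condition R, discard the states with $\pi_i=0$ and take $\mathcal H=L^2(\pi)$, with
$$f_h(i)=P(X_1^t=h\mid S_{t+1}=i),\qquad A_x=QD_x,\qquad\lambda_x(e)=\sum_i\pi_iO(x\mid i)e(i).$$
In this case put $\kappa=k^{3/2}$ and, by convention, $r=1$.

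Under Condition O, take $\mathcal H=\mathbb R^k$ and $\|e\|=|\mathcal Oe|$, with
$$f_h(i)=P(X_1^t=h,\,S_{t+1}=i),\qquad A_x=Q^\top D_x,\qquad\lambda_x(e)=\sum_iO(x\mid i)e(i).$$
In this case put $\kappa=k\ell^{r/2}/\gamma$.

## 3 Estimation

Given $T$ and $\epsilon\in(0,1)$, set
$$\xi=\frac{\epsilon}{3T},\qquad\nu=\frac\xi\ell,\qquad\eta=\Big(\frac{\xi^4}{1200\,kT^2\ell^4\kappa^3}\Big)^2,$$
$$N=\lceil6k\log_2(1/\eta)\rceil,\qquad p=2\ell N,\qquad\tau=\frac{\eta^2\nu^2}{4p}.$$

### 3.1 Estimation of loadings

An *instrument* of length $s$ is a function $\psi:[\ell]^s\to[-1,1]$. It plays the role of a regime indicator. Its *loading* is
$$m_\psi=\sum_h\psi(h)f_h .$$
By (2), the instrument $\psi\otimes1_y$, which maps $hx$ to $\psi(h)1\{x=y\}$, has loading $A_ym_\psi$. Also
$$\lambda_y(m_\psi)=E\big[\psi(X_1^s)1\{X_{s+1}=y\}\big].$$
Loadings are not observed, but their inner products are given by lagged cross-moments.

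**Proposition 1.** *Let $\psi,\varphi$ be instruments of length $s$. Under Condition R,*
$$\langle m_\psi,m_\varphi\rangle=E\big[\psi(X_1,\dots,X_s)\,\varphi(X_{2s+1},\dots,X_{s+2})\big].\tag{3}$$
*Under Condition O,*
$$\langle m_\psi,m_\varphi\rangle=\sum_{w\in[\ell]^r}E\big[\psi(X_1^s)1\{X_{s+1}^{s+r}=w\}\big]\,E\big[\varphi(X_1^s)1\{X_{s+1}^{s+r}=w\}\big].\tag{4}$$

Consider a list of at most $p$ instruments of equal length, and let $\Omega$ be the Gram matrix of their loadings. Let $\widehat\Omega$ be the symmetric matrix of sample versions of (3) or (4), plus $p\tau I$. If every estimate is within $\tau$ of its target, then
$$\Omega\preceq\widehat\Omega\preceq\Omega+\tfrac12\eta^2\nu^2I.\tag{5}$$

The *score* of an instrument $\psi$ against a list $\Psi$ is
$$\widehat\sigma(\psi)=\min_c\Big\{|c|^2+\eta^{-2}\begin{pmatrix}-c\\1\end{pmatrix}^{\!\top}\widehat\Omega\begin{pmatrix}-c\\1\end{pmatrix}\Big\},$$
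where $\widehat\Omega$ belongs to the list $(\Psi,\psi)$. A large score means that $m_\psi$ is not close to a combination of the listed loadings with small coefficients.

### 3.2 Estimation of conditional probabilities

We define the estimate $\widehat P$ one symbol at a time. Suppose it has been defined on words of length $t$, with all conditional probabilities at least $\nu$. For $x\in[\ell]^t$ put
$$\widehat p_s=\widehat P(x_s\mid x_1^{s-1}),\qquad B_s=A_{x_s}/\widehat p_s,\qquad v_s=f_{x_1^s}/\widehat P(x_1^s).$$
Then $v_s=B_sv_{s-1}$, and the true law of the next symbol is proportional to $(\lambda_y(v_t))_y$.

**Fitting a history.** We keep a list $\Psi_s$ of instruments for each length $s$. The list $\Psi_0$ consists of the constant $1$, whose loading is $v_0$. For $s\ge1$, the *extended list* consists of $\Psi_s$ and all $\psi\otimes1_y$ with $\psi\in\Psi_{s-1}$ and $y\in[\ell]$.

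Let $M_s$ and $Z_s$ be the linear maps into $\mathcal H$ whose columns are the loadings of $\Psi_s$ and of the extended list, respectively. Let $\Omega_s=Z_s^*Z_s$. There are known coordinate embeddings $E_s$ and $E_{s,y}$, with mutually orthogonal ranges, such that
$$Z_sE_s=M_s,\qquad Z_sE_{s,y}=A_yM_{s-1}.$$
For coefficient vectors $c_1,\dots,c_t$ and $c_0=1$, put $d_s=E_sc_s-\widehat p_s^{\,-1}E_{s,x_s}c_{s-1}$. Then
$$Z_sd_s=M_sc_s-B_sM_{s-1}c_{s-1}.\tag{6}$$
We fit the whole history at once, by
$$J(x)=\min_{c_1,\dots,c_t}\Big\{\sum_{s=0}^t|c_s|^2+\eta^{-2}\sum_{s=1}^td_s^\top\widehat\Omega_sd_s\Big\}.\tag{7}$$
From now on $c_s$ and $d_s$ denote the values at the minimizer.

**Constructing instruments.** If $J$ is typically large, the lists are inadequate, and the minimizer shows how to improve them. For $1\le s\le t$ and $y\in[\ell]$, define the positive definite quadratic form
$$q_{s,y}(a,b)=\eta^{-4}\big|E_s^\top\widehat\Omega_sa-E_{s+1,y}^\top\widehat\Omega_{s+1}b\big|^2+\eta^{-2}\big(a^\top\widehat\Omega_sa+b^\top\widehat\Omega_{s+1}b\big)+|a|^2+|b|^2 .$$
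Factor it as $q_{s,y}(\theta)=|K_{s,y}\theta|^2$ with $K_{s,y}$ invertible. Put
$$\theta_s(x)=(d_s,\;d_{s+1}/\widehat p_{s+1}).$$
For $s=t$, the second block and all terms containing it are omitted, and we set $x_{t+1}=1$. The *candidates* of length $s$ are
$$\psi_{s,y,j}(h)=E_{x\sim\widehat P}\big[g_{s,y,j}(x)\mid x_1^s=h\big],\qquad g_{s,y,j}(x)=1\{x_{s+1}=y\}\,\frac{\nu^2\,(K_{s,y}\theta_s(x))_j}{2\sqrt{J(x)}}.\tag{8}$$
Lemma 3 shows that $|g_{s,y,j}|\le1$. An unbiased evaluation of a candidate at $h$ is obtained by simulating one continuation of $h$ from $\widehat P$.

**The procedure.** Start with $\Psi_s$ empty for all $s\ge1$. For $t=0,\dots,T-1$, carry out the following steps, going directly to Step 3 when $t=0$.

1. Estimate $\widehat\Omega_1,\dots,\widehat\Omega_t$ and form the candidates (8).
2. If some candidate has score greater than $2$ against the list of its length, append the first such candidate to that list and return to Step 1.
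3. For $\psi\in\Psi_t$ and $y\in[\ell]$, compute an estimate $\widehat\lambda_{y,\psi}$ of $\lambda_y(m_\psi)$. Put $z_y(x)=\sum_{\psi\in\Psi_t}c_{t,\psi}(x)\widehat\lambda_{y,\psi}$. Let $\widetilde P(\cdot\mid x)$ be proportional to the positive part of $z(x)$, or uniform if that part vanishes. Define
$$\widehat P(y\mid x)=(1-\xi)\widetilde P(y\mid x)+\nu .$$

Each instrument and each conditional law is stored with the matrices that define it, and is never changed afterwards. If some $\widehat\Omega$ is not positive semidefinite, or some $\Psi_s$ would exceed $N$ elements, the procedure aborts and returns the uniform law.

**Theorem 1.** *Assume Condition R, and let $\epsilon,\alpha\in(0,1)$. Given independent paths of length $2T$, the procedure returns a law $\widehat P$ on $[\ell]^T$ such that*
$$\mathrm{TV}(\widehat P,P)\le\epsilon$$
*with probability at least $1-\alpha$. The number of paths and the running time are at most $(k\ell T/\epsilon)^C\log(2/\alpha)$ for an absolute constant $C$. The law $\widehat P$ can be evaluated and sampled in polynomial time.*

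Theorem 1 involves no singular value, spectral gap or smallest stationary mass. It covers binary observations of chains with many states, as well as reducible and periodic chains.

**Theorem 2.** *Under Condition O, the conclusions of Theorem 1 hold for every initial law and every transition matrix. The paths have length $T+r-1$, and the bound is $(k\ell^rT/(\gamma\epsilon))^C\log(2/\alpha)$.*

For $r=1$, Theorem 2 removes the rank condition on the transition matrix from the result of Hsu et al. (2012). It is also polynomial in $1/\gamma$, whereas filter stability places a power of $1/\gamma$ in the exponent.

### 3.3 When only one path is observed

Without mixing, averages along one path need not approach their stationary means. They do approach the means of another HMM in the same class, whose initial law is the occupation measure of the hidden path. This is enough for prediction.

**Theorem 3.** *Assume Condition R, and let $\epsilon\in(0,1)$. There is $n_0\le(k\ell/\epsilon)^C$ such that, for $n\ge n_0$, a randomized predictor $\widehat p$ computed from $X_1^n$ in time $(k\ell/\epsilon)^C$ satisfies*
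$$E\,\mathrm{KL}\big(P(X_{n+1}\in\cdot\mid X_1^n)\,\big\|\,\widehat p\,\big)\le\epsilon .$$
*The same holds for a stationary chain under Condition O, with $k\ell/\epsilon$ replaced by $k\ell^r/(\gamma\epsilon)$.*

For these classes, Theorem 3 replaces the cost $\ell^{O(\log k/\epsilon)}$ of Sharan et al. (2018) by a polynomial of fixed degree.

## 4 Summary and Future Work

Stationary reversible HMMs can be learned and predicted in polynomial time from ordinary samples, with no non-degeneracy condition. Lagged cross-moments reveal the geometry of the hidden loadings, and every systematic failure of the fit produces a new instrument.

The polynomials have high degree, and we make no claim of statistical optimality or practical speed. The estimate is a sequential model and need not be an HMM. It remains open whether a proper estimate can be computed efficiently, and whether the optimal risk of Han et al. (2024) is attainable in polynomial time for reversible chains.

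## Appendix A: Regularity Conditions

For a word $w\in[\ell]^t$, write $A_w=A_{w_t}\cdots A_{w_1}$. The analysis of the procedure uses only (2), the bound $\dim\mathcal H\le k$, and the following properties.

**Condition A1.** $\sum_x|\lambda_x(e)|\le\kappa\|e\|$ for all $e\in\mathcal H$.

**Condition A2.** $\sum_{w\in[\ell]^t}\|A_w\|\le\kappa$ for all $t\ge0$, in operator norm.

**Condition A3.** $\|m_\psi\|\le1$ for every instrument $\psi$.

These are not additional assumptions. Lemma 1 derives them from either of Conditions R and O.

## Appendix B: Lemmas and Proofs

**Lemma 1.** *Under Condition R or O, equation (2), Proposition 1 and Conditions A1–A3 hold.*

*Proof.* Assume Condition R. Then $P(S_t=i'\mid S_{t+1}=i)=Q(i,i')$, which gives (2). Given $S_{s+1}$, the strings $(X_s,\dots,X_1)$ and $(X_{s+2},\dots,X_{2s+1})$ are independent by the Markov property, and have the same law by reversibility. Since
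$$m_\psi(i)=E[\psi(X_1^s)\mid S_{s+1}=i],$$
both (3) and A3 follow. Condition A1 holds because $\sum_x|\lambda_x(e)|\le\sum_i\pi_i|e(i)|\le\|e\|$.

For A2, let $\bar e(i)=|e(i)|$. Then $\sum_w|(A_we)(i)|\le(Q^t\bar e)(i)$, and $Q$ is a contraction of $L^2(\pi)$. Hence
$$\sum_w\|A_we\|\le\sum_w\sum_i\sqrt{\pi_i}\,|(A_we)(i)|\le\sqrt k\,\|Q^t\bar e\|\le\sqrt k\,\|e\|.$$
Summing over an orthonormal basis gives A2.

Now assume Condition O. Equation (2) is the forward recursion. The $w$-th entry of $\mathcal Om_\psi$ is $E[\psi(X_1^s)1\{X_{s+1}^{s+r}=w\}]$, which gives (4). Moreover,
$$\|e\|\le\|e\|_1\le\gamma^{-1}\ell^{r/2}\|e\|.$$
Together with $\sum_x|\lambda_x(e)|\le\|e\|_1$ and $\|m_\psi\|_1\le1$, this gives A1 and A3. For each coordinate vector $e_i$ we have $\sum_w\|A_we_i\|_1=1$. Thus $\sum_w\|A_w\|_{1\to1}\le k$, and A2 follows. ∎

In Lemmas 2–5 we assume that every estimated inner product and every $\widehat\lambda_{y,\psi}$ is within $\tau$ of its target. Put
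$$V_s=M_sM_s^*+\eta^2I,\qquad\sigma(\psi)=\langle m_\psi,V_s^{-1}m_\psi\rangle .$$

**Lemma 2.** *The procedure never aborts. When it reaches Step 3, every current candidate satisfies $\sigma(\psi)\le2$.*

*Proof.* By (5), every $\widehat\Omega$ is positive semidefinite. The ridge regression identity gives
$$\sigma(\psi)=\min_c\{|c|^2+\eta^{-2}\|m_\psi-M_sc\|^2\},$$
and the minimizer has $|c|^2\le\sigma(\psi)$. By (5),
$$\sigma\le\widehat\sigma\le\sigma+\tfrac12(1+\sigma).$$
This proves the second claim. It also shows that an appended candidate has $\sigma>1$.

Appending a candidate multiplies $\det V_s$ by $1+\sigma>2$. Suppose $kz$ instruments have been appended to $\Psi_s$. By A3 and the inequality of arithmetic and geometric means,
$$2^{kz}\le\det(V_s/\eta^2)\le(1+z\eta^{-2})^k.$$
Since $1+z\le2^{1+z/2}$, we get $2^z\le2^{1+z/2}\eta^{-2}$. Hence $z\le2+4\log_2(1/\eta)\le6\log_2(1/\eta)$, and so $kz\le N$. ∎

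Define linear maps into $\mathcal H$ by
$$\Gamma_{s,y}(a,b)=\eta^{-2}\big(Z_sa-A_y^*Z_{s+1}b\big).$$
They are used only in the analysis.

**Lemma 3.** *For all $x$ and $\theta$,*
$$q_{s,x_{s+1}}(\theta_s(x))\le4\nu^{-4}J(x),\qquad\|V_s^{1/2}\Gamma_{s,y}\theta\|^2\le9\kappa^2q_{s,y}(\theta).$$
*The first bound, and hence $|g_{s,y,j}|\le1$, requires only that the matrices $\widehat\Omega_s$ be positive semidefinite.*

*Proof.* The first-order conditions for (7) are
$$c_s+\eta^{-2}\big(E_s^\top\widehat\Omega_sd_s-\widehat p_{s+1}^{\,-1}E_{s+1,x_{s+1}}^\top\widehat\Omega_{s+1}d_{s+1}\big)=0,\qquad1\le s\le t.\tag{9}$$
So the first term of $q_{s,x_{s+1}}(\theta_s)$ equals $|c_s|^2\le J$. By (7), the second term is at most $\nu^{-2}J$. Since
$$|d_s|^2=|c_s|^2+\widehat p_s^{\,-2}|c_{s-1}|^2\le\nu^{-2}J,\tag{10}$$
the last two terms are at most $\nu^{-2}J$ and $\nu^{-4}J$. This proves the first bound.

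For the second, write $\theta=(a,b)$ and $q=q_{s,y}(\theta)$. We have
$$M_s^*\Gamma_{s,y}\theta=\eta^{-2}\big(E_s^\top\Omega_sa-E_{s+1,y}^\top\Omega_{s+1}b\big).$$
By (5), the norm of this vector is at most $\sqrt q+\frac12(|a|+|b|)\le2\sqrt q$. By (5) and $\|A_y\|\le\kappa$,
$$\eta\|\Gamma_{s,y}\theta\|\le\kappa\eta^{-1}\big(\|Z_sa\|+\|Z_{s+1}b\|\big)\le\kappa\sqrt{2q}.$$
Adding the squares gives $(4+2\kappa^2)q\le9\kappa^2q$. ∎

**Lemma 4.** *When the procedure reaches Step 3 at stage $t$,*
$$E_{x\sim\widehat P}\sqrt{J(x)}\le\Lambda:=20\,T\ell p\kappa\nu^{-2}.$$

*Proof.* For $t=0$ we have $J=1$, so let $t\ge1$. Fix $x$ and put $u_s=\eta^{-2}Z_sd_s$ and $u_{t+1}=0$. Define
$$\phi_s=u_s-B_{s+1}^*u_{s+1}=\Gamma_{s,x_{s+1}}\theta_s(x).$$
The true vectors satisfy $v_{s+1}=B_{s+1}v_s$ exactly, whether or not the lists approximate them. Therefore the following sum telescopes:
$$\sum_{s=1}^t\langle\phi_s,v_s\rangle=\langle u_1,v_1\rangle=\eta^{-2}\widehat p_1^{\,-1}(E_{1,x_1}c_0)^\top\Omega_1d_1.$$
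On the other hand, multiplying (9) by $c_s^\top$ and summing over $s$ gives
$$1-J=\eta^{-2}\widehat p_1^{\,-1}(E_{1,x_1}c_0)^\top\widehat\Omega_1d_1 .$$
By (5) and (10), the two right-hand sides differ by at most $\sqrt J/2$. Since $J\ge1$,
$$\sqrt J\le2-\sum_{s=1}^t\big\langle\phi_s/\sqrt J,\;v_s\big\rangle.\tag{11}$$

Let $w_{s,y,j}=\Gamma_{s,y}K_{s,y}^{-1}e_j$, where $e_j$ is a coordinate vector. These vectors do not depend on $x$, and $\|V_s^{1/2}w_{s,y,j}\|\le3\kappa$ by Lemma 3. By (8),
$$\phi_s/\sqrt J=2\nu^{-2}\sum_{y,j}g_{s,y,j}(x)\,w_{s,y,j},$$
and the sum has at most $2\ell p$ terms. Because $v_s=f_{x_1^s}/\widehat P(x_1^s)$,
$$E_{x\sim\widehat P}\big[g_{s,y,j}(x)\,v_s\big]=\sum_h\psi_{s,y,j}(h)f_h=m_{\psi_{s,y,j}}.$$
By Lemma 2 and the Cauchy–Schwarz inequality, $|\langle w_{s,y,j},m_{\psi_{s,y,j}}\rangle|\le3\sqrt2\,\kappa$. Taking expectations in (11) gives
$$E\sqrt J\le2+12\sqrt2\,T\ell p\kappa\nu^{-2}\le\Lambda.\qquad∎$$

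**Lemma 5.** *The output satisfies $\mathrm{TV}(\widehat P,P)\le\epsilon$.*

*Proof.* Consider Step 3 at stage $t$, and let
$$\mathcal G=\{x\in[\ell]^t:\sqrt{J(x)}\le\Lambda/\xi\}.$$
Lemma 4 and Markov's inequality give $\widehat P(\mathcal G^c)\le\xi$. By (5), (6) and (7),
$$M_tc_t-v_t=\sum_{s=1}^tB_t\cdots B_{s+1}Z_sd_s,\qquad\|Z_sd_s\|\le\eta\sqrt J .$$
Using A1, $|c_t|\le\sqrt J$ and $\ell\sqrt N\tau\le\eta$, we obtain
$$\sum_y|z_y(x)-\lambda_y(v_t)|\le\eta\sqrt{J(x)}\Big(1+\kappa\sum_{s=1}^t\|B_t\cdots B_{s+1}\|\Big).$$
Under $\widehat P$ the denominators in the $B_s$ cancel. Hence
$$E_{\widehat P}\|B_t\cdots B_{s+1}\|=\sum_{w\in[\ell]^{t-s}}\|A_w\|\le\kappa$$
by A2. Since $\widehat P(x)\lambda_y(v_t)=P(xy)$, it follows that
$$\sum_{x\in\mathcal G}\sum_y|\widehat P(x)z_y(x)-P(xy)|\le\frac{2T\kappa^2\Lambda\eta}{\xi}\le\xi.\tag{12}$$
The last step uses $\Lambda=40T\ell^4\kappa N\xi^{-2}$, the bound $N\le14k\eta^{-1/2}$, and the definition of $\eta$.

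For nonnegative vectors $a\ne0$ and $b$, we have
$$\|a\|_1\,\mathrm{TV}\big(a/\|a\|_1,\;b/\|b\|_1\big)\le\|a-b\|_1 .$$
This remains true for $b=0$ with any law in place of $b/\|b\|_1$. Replacing $z_y$ by its positive part does not increase the left side of (12). Hence
$$\sum_{x\in\mathcal G}P(x)\,\mathrm{TV}\big(P(\cdot\mid x),\widetilde P(\cdot\mid x)\big)\le\xi .$$

Let $\Delta_t=1-\sum_{x\in[\ell]^t}\min\{P(x),\widehat P(x)\}$ be the total variation distance at length $t$. The minimum of two products is at least the product of the minima, so
$$\Delta_{t+1}-\Delta_t\le\sum_x\min\{P(x),\widehat P(x)\}\,\mathrm{TV}\big(P(\cdot\mid x),\widehat P(\cdot\mid x)\big)\le3\xi .$$
The three contributions come from $\mathcal G$, from $\mathcal G^c$, and from the smoothing in Step 3. Thus $\Delta_T\le3T\xi=\epsilon$. ∎

**Proof of Theorems 1 and 2.** Step 1 is executed at most $T(N+1)$ times, and each execution produces at most $2T\ell p$ candidates. So the procedure requests at most $n_q$ expectations of $[-1,1]$-valued functions of a path, where $n_q$ is polynomial. By Proposition 1, accuracy $\tau_0=\tau/(3\ell^r)$ for these expectations gives accuracy $\tau$ for all estimates.

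Answer each request with a fresh batch of $O(\tau_0^{-2}\log(2n_q/\alpha))$ paths, using independent simulations for all evaluations of instruments. The summands are then independent, unbiased and bounded by $1$. By Hoeffding's inequality, all answers are accurate with probability at least $1-\alpha$, and Lemma 5 applies.

It remains to bound the cost of evaluation. Computing $\widehat P(\cdot\mid x_1^s)$ needs only the stored matrices and the numbers $\widehat p_1,\dots,\widehat p_s$. Working from left to right, a word is therefore evaluated or sampled by solving at most $T$ linear systems of size at most $TN$. Evaluating an instrument needs one such pass and one further system. It never requires evaluating another instrument. All costs are thus polynomial. ∎

For the remaining proofs, let $P_i$ be the law of the observations given $S_1=i$.

**Lemma 6.** *Assume Condition R. Let $\omega$ be a law on the support of $\pi$, and put $\zeta=\|\omega Q-\omega\|_1$. There is an HMM $P'$ with at most $k$ states that satisfies Condition R and whose law on words of any length $W$ is within total variation $Wk\zeta$ of $\sum_i\omega_iP_i$.*

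*Proof.* Order the states so that $\omega_i/\pi_i$ is nonincreasing. The flux
$$\Phi(i,i')=\omega_iQ(i,i')-\omega_{i'}Q(i',i)=\pi_iQ(i,i')\Big(\frac{\omega_i}{\pi_i}-\frac{\omega_{i'}}{\pi_{i'}}\Big)$$
is nonnegative for $i<i'$. By antisymmetry, for each $j$,
$$\sum_{i\le j<i'}\Phi(i,i')=\sum_{i\le j}(\omega-\omega Q)_i\le\zeta .$$
Summing over $j$ gives $\sum_{i<i'}\Phi(i,i')\le k\zeta$.

On the support of $\omega$, define $Q'$ off the diagonal by
$$\omega_iQ'(i,i')=\min\{\omega_iQ(i,i'),\;\omega_{i'}Q(i',i)\},$$
and put the remaining mass on the diagonal. Then $(\omega,Q')$ satisfies Condition R, and
$$\sum_i\omega_i\,\mathrm{TV}\big(Q(i,\cdot),Q'(i,\cdot)\big)=\sum_{i<i'}\Phi(i,i')\le k\zeta .$$
Keep the emissions unchanged, and couple the two chains step by step from a common state drawn from $\omega$. The $Q'$-chain has law $\omega$ at all times, so the chains first separate at any given step with probability at most $k\zeta$. ∎

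To run the procedure on a single path $X_1^m$, let $W=2T+r$ and $\bar m=m-W+1$. Answer each request by averaging over the $\bar m$ windows of length $W$, with independent simulations, and round the answer to the nearest multiple of $\tau_0/2$. Let $\omega$ be the empirical law of $S_1,\dots,S_{\bar m}$, and put $\bar P=\sum_i\omega_iP_i$.

**Lemma 7.** *Assume Condition R or O, and run the procedure with target accuracy $\epsilon'$. If $m$ exceeds a fixed polynomial in $k,W,n_q,1/\tau_0$ and $1/\beta$, then $\mathrm{TV}(\widehat P,\bar P)\le2\epsilon'$ on $[\ell]^T$ with probability at least $1-3\beta$.*

*Proof.* Fix $F:[\ell]^W\to[-1,1]$. Within each residue class of $t$ modulo $W$, the variables $F(X_t^{t+W-1})-P_{S_t}F$ are martingale differences bounded by $2$. By Azuma's inequality, for $\bar m\ge W$, the window average of $F$ differs from $\bar PF$ by more than $z$ with probability at most
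$$2W\exp\{-\bar mz^2/(16W)\}.$$

Each request is determined by the earlier rounded answers. Hence all possible requests lie in a deterministic set of at most $n_q(7/\tau_0)^{n_q}$ functions. By a union bound, with probability at least $1-\beta$ all their window averages are within $\tau_0/8$ of their $\bar P$-means. By Hoeffding's inequality, with probability at least $1-\beta$ the simulations change no answer by more than $\tau_0/8$. After rounding, every answer is within $\tau_0/2$ of its $\bar P$-mean.

Under Condition O, the law $\bar P$ itself satisfies Condition O. Lemma 5 is a deterministic statement, so it applies to $\bar P$.

Under Condition R, write $\delta_i$ for the point mass at $i$. Then
$$\bar m(\omega Q-\omega)=\sum_{t\le\bar m}\big(Q(S_t,\cdot)-\delta_{S_{t+1}}\big)+\delta_{S_{\bar m+1}}-\delta_{S_1}.$$
The sum is a martingale with expected squared Euclidean norm at most $\bar m$, so $E\zeta\le3\sqrt{k/\bar m}$. With probability at least $1-\beta$, Lemma 6 therefore gives a reversible $P'$ within $\tau_0/4$ of $\bar P$. All answers are then within $\tau_0$ of their $P'$-means. Lemma 5, applied to $P'$, gives
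$$\mathrm{TV}(\widehat P,\bar P)\le\epsilon'+\tau_0/4\le2\epsilon'.\qquad∎$$

**Proof of Theorem 3.** Set
$$\beta=\frac{\epsilon}{20\log(2\ell)},\qquad\vartheta=\frac\beta k,\qquad T=\Big\lceil\frac2\epsilon\log\frac4\vartheta\Big\rceil,\qquad\epsilon'=\beta\vartheta .$$
Let $n_1\ge kW/\beta$ be large enough for Lemma 7, and put $n_0=2n_1+T$.

Draw $m$ uniformly from $\{n_1+1,\dots,2n_1\}$ and, independently, $j$ uniformly from $\{0,\dots,T-1\}$. Run the procedure on $X_{n-j-m+1}^{n-j}$. Let $P^\circ$ be the equal mixture of its output and the uniform law on $[\ell]^T$. Predict with
$$\widehat p=P^\circ(\cdot\mid X_{n-j+1}^n).$$

The risk equals $E[-\log\widehat p(X_{n+1})]-H(X_{n+1}\mid X_1^n)$, where $H$ denotes entropy. Conditioning further on $S_{n-j+1}$ gives
$$H(X_{n+1}\mid X_1^n)\ge H(X_{j+1}\mid X_1^j,S_1).$$
By stationarity we may shift time so that the training data are $X_1^m$. Given $S_{m+1}$, the block $X_{m+1}^{m+T}$ is independent of these data. Averaging over $j$ and using the chain rule, we obtain
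$$\text{risk}\le\frac1T\,E\,\mathrm{KL}\big(P_{S_{m+1}}\,\|\,P^\circ\big),\tag{13}$$
where both laws are on $[\ell]^T$. The logarithm of their ratio never exceeds $T\log(2\ell)$.

Suppose $S_{m+1}=i$ and $\omega_i<\vartheta$. Then $i$ has been visited fewer than $2\vartheta n_1+W$ times up to time $m+1$. On any hidden path, this can happen for at most $2\vartheta n_1+W$ values of $m$ for each $i$. Hence
$$\Pr(\omega_{S_{m+1}}<\vartheta)\le2k\vartheta+kW/n_1\le3\beta .$$
Together with Lemma 7, outside an event of probability at most $6\beta$ we have
$$\bar P\ge\vartheta P_{S_{m+1}}\qquad\text{and}\qquad\mathrm{TV}(\widehat P,\bar P)\le2\beta\vartheta .$$
In that case the set $\{\widehat P<\bar P/2\}$ has $\bar P$-mass at most $4\beta\vartheta$, and so has $P_{S_{m+1}}$-mass at most $4\beta$. Outside this set, $P_{S_{m+1}}/P^\circ\le4/\vartheta$. By (13),
$$\text{risk}\le\frac{\log(4/\vartheta)}{T}+10\beta\log(2\ell)\le\epsilon .$$
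Both $n_0$ and the running time are polynomial in the stated parameters. ∎
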